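# Multiply robust estimation of average treatment effects with a number of covariates proportional to the sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fitting a logistic propensity score model with $d$ coefficients biases the usual estimators of the average treatment effect. When the outcome regression is unrestricted, existing corrections need a sample size $n$ of order at least $d^{3/2}$. In this article, we show that order $d$ is enough. We balance each treatment group on a score that stacks all candidate propensity and outcome models, and remove the resulting bias by a jackknife of logarithmic order. For sub-Gaussian covariates with an unknown distribution and $d\le cn$, the estimator has mean squared error $O(1/n)$ if any one candidate model is correct. It is asymptotically normal if $d=o(n)$. No estimator attains the root-$n$ rate uniformly if $d/n\to\infty$.

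## 1 Introduction

Observational studies often adjust for many covariates, because doing so makes ignorability more credible. The usual working models are a logistic regression for the treatment and a linear regression for the outcome. When the number of coefficients $d$ is fixed, the average treatment effect (ATE) can be estimated at the root-$n$ rate if either model is correct. When $d$ grows, fitting the propensity score creates a bias of order $d/n$, which exceeds the standard error once $d\gg n^{1/2}$. The sample size needed to overcome this bias has been studied in three settings:

1. If the outcome model is correct, least squares tolerates $d$ proportional to $n$ (Cattaneo et al., 2018; Yadlowsky, 2022), but it offers no protection against misspecification.
2. If both models are correct and the covariates are Gaussian or similarly structured, the proportional regime is again accessible (Celentano and Wainwright, 2023; Chen et al., 2024; Jiang et al., 2025).
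3. If only the propensity score model is correct, Su et al. (2023) showed for sub-Gaussian covariates that inverse probability weighting (IPW) requires $n\gtrsim d^2$. They gave a de-biased version that requires $n\gtrsim d^{3/2}$, up to logarithms. Lin et al. (2024) obtained the same exponent for jackknifed Z-estimators; see also Cattaneo et al. (2019).

Other recent methods do not close the gap in the third setting. Those based on sparsity need fewer than $n^{1/2}$ nonzero coefficients (Liu et al., 2023). Those for general learners leave a remainder equal to the squared learning error, which here is of order $d/n$ (Gu, 2026; Hu and Simchi-Levi, 2026). Higher-order influence functions allow nearly linear dimension when the inverse propensity score is linear in a known basis (Liu et al., 2017), which the logistic model does not provide. To our knowledge, it has been open whether the exponent $3/2$ can be lowered to one, even without asking for double robustness.

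In this article, we answer this question affirmatively with a multiply robust estimator. We start from the double score idea of Yang and Zhang (2020). They stack the scores of all candidate propensity and prognostic models and balance on the stack, separately for each treatment level. One correct component then suffices, and the price of the added dimension is paid by a de-biasing step. Their dimension is fixed and they balance by nearest neighbors. We stack the regressors of the candidate models and balance their means by exponential tilting. This turns the union of all candidate models into a single estimating equation. Unlike the logistic likelihood equation, it is an entire function of its parameter, which is what allows us to remove the bias to all orders.

Our de-biasing step draws on several earlier ideas. Unbiased estimation of the terms of a Taylor expansion appears in Robins et al. (2008), Koltchinskii and Li (2023), and Chang and Kuchibhotla (2026). The higher-order jackknife is that of Schucany et al. (1971), and our change of variable is from Barvinok (2016). We also use the isometry of Bargmann (1961); Stefanski (1989) used complex Gaussian noise for unbiased estimation of functions of a normal mean. The step we believe to be new bounds the variance of the jackknife by perturbing the *population* equation with complex Gaussian noise. The empirical equation therefore need not concentrate, and no logarithmic factor is lost.

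The article is organized as follows. Section 2 gives the assumptions and the stacked score. Section 3 constructs the estimator. Section 4 states its properties and a lower bound. Section 5 extends the result to general estimating equations, and Section 6 discusses limitations. All proofs are in the supplementary material.

## 2 Notation, assumptions, and the stacked score

We observe independent copies $O_1,\dots,O_n$ of $O=(X,A,Y)$. Here $X$ is a covariate vector, $A$ is a binary treatment, and $Y=Y(A)$ for potential outcomes $Y(0)$ and $Y(1)$. Let
$$e(X)=\mathbb P(A=1\mid X),\qquad \mu_a(X)=\mathbb E\{Y(a)\mid X\},\qquad \psi_a=\mathbb E\{Y(a)\}.$$
The ATE is $\tau=\psi_1-\psi_0$.

We posit $J$ logistic models for $e(X)$ and $K$ linear models for $\mu_a(X)$, each with its own known regressors. The *stacked score* $S_a=S_a(X)$ is a basis of the span of the regressors in the $J$ propensity score models and the $K$ models for $\mu_a$. The outcome models of the other treatment level are left out. Let $d_a$ be the dimension of $S_a$ and $d=\max(d_0,d_1)$. The constant $\kappa\ge1$ below does not depend on $n$, but everything else may.

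**Assumption 1.** $Y(a)$ is independent of $A$ given $X$, for $a=0,1$.

**Assumption 2.** $\mathbb E|\operatorname{logit}e(X)|\le\kappa$.

Assumption 2 is weaker than strict overlap. It also covers logistic models with Gaussian covariates and bounded signal strength.

**Assumption 3.** For $a=0,1$ and every unit vector $u$,
$$\mathbb E(u^{\mathrm T}S_a)^2\ge\kappa^{-2},\qquad \mathbb E\exp\{(u^{\mathrm T}S_a)^2/\kappa^2\}\le2,\qquad \mathbb E\{Y(a)^4\}\le\kappa^4 .$$

The distribution of $S_a$ is otherwise unknown, its coordinates may be dependent, and no sparsity is imposed.

Write $B_a=\mathbf 1(A=a)$ and define
$$U_a(O;\theta)=\{B_a\exp(\theta^{\mathrm T}S_a)-(1-B_a)\}S_a,\qquad g_a(O;\theta)=B_a\{1+\exp(\theta^{\mathrm T}S_a)\}Y. \tag{1}$$
The equation $\mathbb E\,U_a(O;\theta)=0$ says that group $a$, weighted by $1+\exp(\theta^{\mathrm T}S_a)$, matches the whole population in the mean of $S_a$.

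**Lemma 1 (Balancing on the stacked score).** *Under Assumptions 1–3, the equation $\mathbb E\,U_a(O;\theta)=0$ has a unique real solution $\theta_a^*$, whose norm is bounded by a constant depending only on $\kappa$. If any one of the $J+K$ candidate models is correct, then $\psi_a=\mathbb E\,g_a(O;\theta_a^*)$.*

The identity in Lemma 1 is the familiar robustness of calibration weights (Graham et al., 2012; Zhao and Percival, 2017; for multiple models, see Han and Wang, 2013). The difficulty is to estimate its right-hand side when $d$ is of order $n$.

## 3 The de-biased estimator of the ATE

### 3.1 A polynomial version of the balancing estimator

A jackknife of high order removes the bias of a polynomial in sample means exactly. We therefore first replace the balancing estimator by a polynomial. Let $\mathbb P_I$ denote an average over a subsample, and consider the regularized equation
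$$(1-t)\theta+t\,\mathbb P_IU_a(O;\theta)=0. \tag{2}$$
At $t=0$ its solution is zero, and at $t=1$ it is the balancing equation. It has a unique power series solution $\theta(t)=\sum_{k\ge1}\theta^{(k)}t^k$. Indeed, $\theta^{(k)}$ is the coefficient of $t^{k-1}$ in $\theta(t)-\mathbb P_IU_a\{O;\theta(t)\}$, which involves only $\theta^{(1)},\dots,\theta^{(k-1)}$.

Even in the population, this series need not converge at $t=1$. We therefore change the variable. For a tuning constant $\eta\in(0,1]$, let
$$t(z)=-\eta\log\{1-(1-e^{-1/\eta})z\},\qquad R=\frac{1-e^{-1-1/\eta}}{1-e^{-1/\eta}}>1,\qquad M=\Big\lceil\frac{\log n}{\log R}\Big\rceil. \tag{3}$$
The map $t(z)$ fixes $0$ and $1$, and sends the disc $|z|\le R$ into a thin neighborhood of $[0,1]$.

### 3.2 The algorithm

For $a=0,1$, we proceed as follows.

**Step 1.** Form the stacked score $S_a$ for every unit.

**Step 2.** Divide the first $Mm$ units into $M$ blocks of size $m=\lfloor n/M\rfloor$.

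**Step 3.** For each nonempty $I\subset\{1,\dots,M\}$, let $\mathbb P_I$ be the average over the blocks in $I$, and solve (2) as a power series. Let $f_{a,I}$ be the sum of the coefficients of $z^0,\dots,z^{M-1}$ in $\mathbb P_I\,g_a[O;\theta\{t(z)\}]$.

**Step 4.** Compute
$$\hat\psi_a=\frac1{M!}\sum_{I\ne\emptyset}(-1)^{M-|I|}\,|I|^M f_{a,I}. \tag{4}$$

The estimator of the ATE is $\hat\tau=\hat\psi_1-\hat\psi_0$. It is linear in the outcomes, with weights that depend only on treatments and covariates. Step 3 uses only truncated power series arithmetic. Because $M=O(\log n)$, the total number of arithmetic operations is polynomial in $n$ and $d$.

## 4 Main results

### 4.1 Root-$n$ estimation

Let $w_a=\exp(\theta_a^{*\mathrm T}S_a)$ and $b_a=\{\mathbb E(B_aw_aS_aS_a^{\mathrm T})\}^{-1}\mathbb E(B_aw_aS_aY)$. Define
$$\varphi_a=B_a(1+w_a)(Y-b_a^{\mathrm T}S_a)+b_a^{\mathrm T}S_a-\psi_a,\qquad \varphi=\varphi_1-\varphi_0,\qquad V=\mathbb E\varphi^2 .$$

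**Theorem 1.** *There is an $\eta_0>0$, depending only on $\kappa$, with the following property. For each $\eta\in(0,\eta_0]$ there are $c,C>0$, depending only on $(\kappa,\eta)$, such that if Assumptions 1–3 hold, at least one candidate model is correct for each $a$, and $d\le cn$, then*
$$|\mathbb E\hat\tau-\tau|\le\frac Cn,\qquad \mathbb E\Big\{\hat\tau-\tau-\frac1n\sum_{i=1}^n\varphi(O_i)\Big\}^2\le\frac{C(d+\log n)}{n^2},\qquad \mathbb E(\hat\tau-\tau)^2\le\frac Cn .$$

The estimator does not use knowledge of which model is correct. If a propensity score model is correct, the outcome regressions are arbitrary. If the outcome models are correct, the propensity score is restricted only by Assumption 2. The function $\varphi$ is the influence function that the balancing estimator has when $d$ is fixed. If models of both kinds are correct, it is the efficient influence function of Hahn (1998).

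**Remark 1.** Assumption 3 requires the basis $S_a$ to be well conditioned, but this can be arranged. Suppose that it holds only after whitening by the unknown matrix $\Sigma=\mathbb E S_aS_a^{\mathrm T}$. Set aside a number of units of order $d+\log n$. With probability at least $1-1/n$, their Gram matrix $\hat\Sigma$ lies between $\Sigma/2$ and $2\Sigma$ (Vershynin, 2018, Theorem 4.6.1). On that event, Theorem 1 applies to the remaining units, with score $\hat\Sigma^{-1/2}S_a$ and constant $\sqrt2\kappa$.

### 4.2 Necessity of linear scaling

**Theorem 2.** *There is an absolute constant $\kappa_0$ such that, for $\kappa\ge\kappa_0$, $d\ge2$ and $S_0=S_1=(1,X^{\mathrm T})^{\mathrm T}\in\mathbb R^d$,*
$$\inf_{\tilde\tau}\,\sup\,\{\mathbb E(\tilde\tau-\tau)^2\}^{1/2}\ge\frac1{24}\min\Big\{1,\frac{(d-1)^{1/2}}n\Big\}.$$
*The supremum is over laws satisfying Assumptions 1–3 under which the logistic and linear models in $S_a$ are all correct.*

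The proof is the standard mixture argument for dense quadratic functionals. Together, Theorems 1 and 2 show that the largest dimension compatible with root-$n$ estimation is of exact order $n$.

### 4.3 Variance estimation and inference

We estimate $V$ by replication. Divide the sample into
$$Q=\lfloor\{n/(d+\log n)\}^{1/2}\rfloor$$
groups of size $n_Q=\lfloor n/Q\rfloor$, and run Steps 1–4 within each group. Let $\hat V$ be $n_Q$ times the sample variance of the $Q$ resulting estimates of $\tau$.

**Theorem 3.** *Fix $\kappa$ and $\eta\le\eta_0$. Consider any sequence of laws satisfying the conditions of Theorem 1, with $d=o(n)$ and $V$ bounded away from zero. Then $\hat V/V\to1$ in probability, and $(n/\hat V)^{1/2}(\hat\tau-\tau)\to\mathcal N(0,1)$ in distribution.*

Because the sequence of laws is arbitrary, the Wald interval is asymptotically valid uniformly over the union of the candidate models.

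## 5 Extension to general estimating equations

Steps 2–4 apply to any estimating function $U(O;\theta)$, with $\theta$ of dimension $d$, and any scalar function $g(O;\theta)$. Write $\bar U=\mathbb EU$ and $\bar g=\mathbb Eg$, and let $D$ denote differentiation. Transposes of complex vectors are taken without conjugation.

**Assumption 4.** There are constants $L,\rho\ge1$ and $\lambda\in(0,1]$ such that:

(i) $U(O;\cdot)$ and $g(O;\cdot)$ are entire on $\mathbb C^d$ and real on $\mathbb R^d$;

(ii) $\mathbb E|u^{\mathrm T}U(O;\theta)|^2\le L^2$ and $\mathbb E|g(O;\theta)|^2\le L^2$ for all $u,\theta\in\mathbb C^d$ with $\|u\|\le1$ and $\|\theta\|\le4\rho$;

(iii) $\bar U(\theta^*)=0$ for some real $\theta^*$ with $\|\theta^*\|\le\rho$, and $u^{\mathrm T}D\bar U(\theta)u\ge\lambda\|u\|^2$ for all real $u$ and all real $\theta$ with $\|\theta\|\le2\rho$.

The target is $\psi^*=\bar g(\theta^*)$, with influence function
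$$\varphi^*(O)=g(O;\theta^*)-\psi^*-D\bar g(\theta^*)\{D\bar U(\theta^*)\}^{-1}U(O;\theta^*).$$

**Theorem 4.** *Under Assumption 4, the conclusions of Theorem 1 hold for the estimator $\hat\psi$ in (4), with $(\hat\tau,\tau,\varphi)$ replaced by $(\hat\psi,\psi^*,\varphi^*)$ and $\kappa$ replaced by $(L,\rho,\lambda)$.*

**Example 1.** In a correct logistic model satisfying Assumptions 2 and 3, the coefficient vector is $\theta_0^*$. Taking $U=U_0$ and $g=v^{\mathrm T}\theta$ for a unit vector $v$ gives a root-$n$ estimator of any such contrast when $d\le cn$.

**Example 2.** For a misspecified linear regression of $Y$ on $S$, take $U=S(S^{\mathrm T}\theta-Y)$ and $g=v^{\mathrm T}\theta$. By the Cauchy–Schwarz inequality, Assumption 4 holds if $\mathbb EY^4\le\kappa^4$ and, for all unit $u$, $\mathbb E(u^{\mathrm T}S)^2\ge\kappa^{-2}$ and $\mathbb E(u^{\mathrm T}S)^4\le\kappa^4$. The estimator of a projection coefficient is then asymptotically linear whenever $d=o(n)$. The best earlier condition known to us is $d\log^2n=o(n)$ (Chang and Kuchibhotla, 2026).

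## 6 Discussion

We have shown that a constant number of observations per coefficient suffices for multiply robust root-$n$ estimation of the ATE, and that this order cannot be improved.

The result has several limitations. We do not determine the largest admissible ratio $d/n$, and we prove asymptotic normality only for $d=o(n)$. The tuning constant requires a bound on $\kappa$. The exponent in the running time can be large and the weights can be negative, so the construction establishes what is attainable and has not been evaluated numerically. When only a propensity score model is correct, $V$ need not equal the limiting variance of likelihood-based IPW. Finally, some restriction like Assumption 3 is unavoidable. For a discrete covariate with $d$ levels of arbitrary probabilities, the minimax error is at least of order $d/(n\log n)$ when $d\lesssim n\log n$ (Zeng et al., 2024).

---

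# Supplementary Material

Section S1 proves Lemma 1. Section S2 proves Theorem 4, from which Section S3 deduces Theorems 1 and 3. Section S4 proves Theorem 2. The constant $C$ may change from line to line and never depends on $n$ or $d$.

## S1 Proof of Lemma 1

Fix $a$, drop it from the notation, and let $\pi=\mathbb P(A=a\mid X)$. For real $u$, Assumption 3 gives
$$\mathbb E\exp(u^{\mathrm T}S)\le2\exp(\kappa^2\|u\|^2/4),\qquad \mathbb E(u^{\mathrm T}S)^2\le\kappa^2\|u\|^2,\qquad \mathbb E(u^{\mathrm T}S)^4\le2\kappa^4\|u\|^4. \tag{S1}$$

Let $p_0=1/(12\kappa^8)$ and $\pi_0=\{1+\exp(\kappa/p_0)\}^{-1}$, and let $u$ be a unit vector. By the Paley–Zygmund inequality, $|u^{\mathrm T}S|\ge1/(2\kappa)$ with probability at least $3p_0$. By Markov's inequality, each of the events $\min(\pi,1-\pi)<\pi_0$ and $|\theta^{\mathrm T}S|>\kappa\|\theta\|/p_0$ has probability at most $p_0$. Therefore
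$$\mathbb E\{(1-\pi)|u^{\mathrm T}S|\}\ge\frac{p_0\pi_0}{\kappa},\qquad \mathbb E\{\pi\exp(\theta^{\mathrm T}S)(u^{\mathrm T}S)^2\}\ge\frac{p_0\pi_0}{4\kappa^2}\exp\Big(-\frac{\kappa\|\theta\|}{p_0}\Big). \tag{S2}$$

The function $\mathcal L(\theta)=\mathbb E\{\pi\exp(\theta^{\mathrm T}S)-(1-\pi)\theta^{\mathrm T}S\}$ has gradient $\bar U$, and it is strictly convex by (S2). For all real $x$,
$$\pi\exp(x)-(1-\pi)x\ge(1-\pi)|x|+2\log\pi.$$
This is clear for $x\le0$, and for $x>0$ it follows from $\exp(x+\log\pi)\ge2(x+\log\pi)$. Also $\mathbb E\log(1/\pi)\le1+\kappa$ by Assumption 2. Hence
$$\mathcal L(\theta)\ge p_0\pi_0\|\theta\|/\kappa-2(1+\kappa).$$
Since $\mathcal L(0)\le1$, there is a unique minimizer $\theta^*$, and $\|\theta^*\|\le\rho:=\kappa(2\kappa+3)/(p_0\pi_0)$.

Suppose that a propensity score model is correct. Then $(1-\pi)/\pi=\exp(\theta^{\mathrm T}S)$ for some $\theta$. This $\theta$ solves $\bar U=0$, so it equals $\theta^*$, and $\bar g(\theta^*)=\mathbb E(BY/\pi)=\psi$.

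Suppose instead that an outcome model is correct. Then $\mu(X)=\beta^{\mathrm T}S$ for some $\beta$, and the balancing equation gives
$$\bar g(\theta^*)=\beta^{\mathrm T}\mathbb E[B\{1+\exp(\theta^{*\mathrm T}S)\}S]=\beta^{\mathrm T}\mathbb ES=\psi.\qquad\square$$

## S2 Proof of Theorem 4

Let $\mathcal B$ be the space of pairs $w=(w^U,w^g)$ of maps from $\{\theta\in\mathbb C^d:\|\theta\|\le3\rho\}$ to $\mathbb C^d$ and $\mathbb C$ that are continuous, and holomorphic in the interior. It is a separable Banach space under $\|w\|=\max(\sup\|w^U\|,\sup|w^g|)$.

Put $W=\{U(O;\cdot),g(O;\cdot)\}$ and $\bar w=\mathbb EW$. The mean value property and Assumption 4(ii) show that $\mathbb E\|W\|^2<\infty$. This moment may be very large, and we use only its finiteness.

For any complex $h=h(O)$ with $\mathbb E|h|^2\le1$, the Cauchy–Schwarz inequality gives
$$\mathbb E(hW)\ \text{is holomorphic and bounded by } L \text{ on } \|\theta\|<4\rho. \tag{S3}$$
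Taking $h$ proportional to $\overline{\Lambda(W)}$, we obtain, for every bounded linear functional $\Lambda$ on $\mathcal B$,
$$\mathbb E|\Lambda(W)|^2\le L^2\|\Lambda\|^2. \tag{S4}$$

For $w\in\mathcal B$, let $\theta_w(t)$ be the power series solving $(1-t)\theta+t\,w^U(\theta)=0$. Define $F_w(z)=w^g[\theta_w\{t(z)\}]$, and let $f(w)$ be the sum of its first $M$ coefficients. By the recursion below (2) and induction, the $k$th coefficient of $\theta_w$ is a polynomial of degree at most $k$ in the Taylor coefficients of $w^U$ at zero. Since $t(0)=0$, it follows that $f$ is a continuous polynomial on $\mathcal B$ of degree at most $M$. Step 3 computes $f(\mathbb P_IW)$.

**Lemma S1.** *There is a $\delta\in(0,1]$, depending only on $(L,\rho,\lambda)$, such that for $\eta\le\delta/2$,*
$$\sup_{\|w-\bar w\|\le\delta}|f(w)|\le C,\qquad |f(\bar w)-\psi^*|\le\frac Cn,\qquad \mathbb E\big|Df(\bar w)[W-\bar w]-\varphi^*\big|^2\le\frac C{n^2}.$$

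*Proof.* We first solve the population equation for $s\in[0,1]$. The field $G_s(\theta)=(1-s)\theta+s\bar U(\theta)$ is $\lambda$-strongly monotone on the real ball of radius $2\rho$. On the sphere $\|\theta-\theta^*\|=\rho$, both $(\theta-\theta^*)^{\mathrm T}\theta$ and $(\theta-\theta^*)^{\mathrm T}\bar U(\theta)$ are nonnegative. By Brouwer's theorem, $G_s$ has a zero $\theta_s$ in the ball bounded by this sphere, and it is unique by monotonicity.

We have $\theta_0=0$ and $\theta_1=\theta^*$. For $s<1$, monotonicity gives $(\theta_s-\theta^*)^{\mathrm T}\theta_s\le0$, so $\|\theta_s\|\le\rho$. It also gives
$$\lambda\|\theta_s-\theta_{s'}\|\le\|G_s(\theta_{s'})\|\le(L+\rho)|s-s'|. \tag{S5}$$
The real matrix $H_s=DG_s(\theta_s)$ satisfies $\|H_s^{-1}\|\le1/\lambda$.

Now let $t$ be complex with $|t-s|<\delta$, and let $\|w-\bar w\|\le\delta$. Write
$$(1-t)\theta+t\,w^U(\theta)=G_s(\theta)+E(\theta).$$
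Then $\|E\|\le(L+3\rho+2)\delta$ on the complex ball of radius $3\rho$. On the ball of radius $2\rho$, Cauchy's estimates give $\|DE\|\le C\delta$ and $\|D^2\bar U\|\le C$.

Consider $\Phi(\theta)=\theta-H_s^{-1}\{G_s(\theta)+E(\theta)\}$ on the complex ball $\|\theta-\theta_s\|\le\varepsilon$, where $\varepsilon\le\rho$. There $\|D\Phi\|\le C(\varepsilon+\delta)$, and $\|\Phi(\theta_s)-\theta_s\|\le C\delta$. Choose $\varepsilon$ and then $\delta$ so that these two bounds are at most $1/2$ and $\varepsilon/4$, and so that $2\delta(L+\rho)/\lambda\le\varepsilon/2$.

Then $\Phi$ has a unique fixed point in this ball, and the fixed point lies within $\varepsilon/2$ of $\theta_s$. It is the uniform limit of the iterates of $\Phi$, so it is holomorphic in $t$ and along complex lines in $w$. If $t$ is within $\delta$ of both $s$ and $s'$, then (S5) and uniqueness show that the two fixed points coincide. We thus obtain a holomorphic solution on $\Omega=\{t:\operatorname{dist}(t,[0,1])<\delta\}$, with norm at most $2\rho$. It vanishes at $t=0$, so its Taylor series there is $\theta_w(t)$.

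For $|z|\le R$, the number $1-(1-e^{-1/\eta})z$ has positive real part and modulus in $[e^{-1-1/\eta},2]$. Hence
$$\operatorname{Re}t(z)\in[-\eta\log2,\,1+\eta],\qquad |\operatorname{Im}t(z)|\le\pi\eta/2,$$
so $t(z)\in\Omega$. It follows that $F_w$ is holomorphic and bounded by $L+1$ on $|z|\le R$, and its $k$th coefficient is at most $(L+1)R^{-k}$ in modulus. Because $R^{-M}\le1/n$,
$$|f(w)|\le C,\qquad |f(w)-F_w(1)|\le C/n\qquad(\|w-\bar w\|\le\delta).$$
As $F_{\bar w}(1)=\psi^*$, this proves the first two claims.

Implicit differentiation of $w^U\{\theta_w(1)\}=0$ shows that the derivative of $F_w(1)$ at $\bar w$ is
$$\Lambda^*(w)=w^g(\theta^*)-D\bar g(\theta^*)\{D\bar U(\theta^*)\}^{-1}w^U(\theta^*).$$
Thus $\Lambda^*(W-\bar w)=\varphi^*$. Cauchy's estimate along complex lines gives $\|Df(\bar w)-\Lambda^*\|\le C/n$, and (S4) yields the third claim. $\square$

Expand $f(\bar w+h)=\sum_{r=0}^MT_r(h,\dots,h)$, where $T_r$ is symmetric and $r$-linear. For independent copies $W_i$ of $W$, let
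$$v_r=\mathbb E|T_r(W_1-\bar w,\dots,W_r-\bar w)|^2 .$$
The next lemma is the main estimate. The factor $r!$ on its left-hand side is what avoids a logarithmic loss.

**Lemma S2.** *For $1\le r\le M$, we have $r!\,v_r\le C^r(d+M)^{r-1}$.*

*Proof.* Let $(\chi_j)$ be a real orthonormal basis of the mean-zero square-integrable functions of $O$, and put $w_j=\mathbb E(\chi_jW)$. The kernel defining $v_r$ has mean zero in each argument, so Parseval's identity gives
$$v_r=\sum_{j_1,\dots,j_r}|T_r(w_{j_1},\dots,w_{j_r})|^2 .$$
Let $v_{r,N}$ be this sum restricted to indices at most $N$. Let $\gamma_1,\dots,\gamma_N$ be independent standard complex Gaussian variables, with $\mathbb E|\gamma_j|^2=1$, and set $\Gamma=\sum_{j\le N}\gamma_jw_j$.

*An exact identity.* Homogeneous polynomials in $(\gamma_j)$ of different degrees are orthogonal, by rotation invariance. For a symmetric array $(c_{j_1\cdots j_k})$, Wick's formula gives
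$$\mathbb E\Big|\sum c_{j_1\cdots j_k}\gamma_{j_1}\cdots\gamma_{j_k}\Big|^2=k!\sum|c_{j_1\cdots j_k}|^2 .$$
For $\sigma>0$, we have $Df(\bar w+\sigma\Gamma)[w_j]=\sum_rr\sigma^{r-1}T_r(w_j,\Gamma,\dots,\Gamma)$. Therefore
$$\sum_{r=1}^Mr\,r!\,\sigma^{2r-2}v_{r,N}=\mathbb E\sum_{j\le N}\big|Df(\bar w+\sigma\Gamma)[w_j]\big|^2\le L^2\,\mathbb E\|Df(\bar w+\sigma\Gamma)\|^2, \tag{S6}$$
where the inequality follows from Bessel's inequality and (S4).

*The size of $\Gamma$.* We use a standard consequence of Dudley's entropy bound and Gaussian concentration (Vershynin, 2018, Chapters 5 and 8). Suppose that a centered Gaussian process $\xi$ is indexed by a product of two Euclidean unit balls of total dimension $k$, has standard deviation at most $L$, and is $L$-Lipschitz in $L^2$. Then, for $q\ge1$,
$$(\mathbb E\sup|\xi|^q)^{1/q}\le CL(k^{1/2}+q^{1/2}).$$

Consider the process $u^{\mathrm T}\Gamma^U(\theta)$ on $\|u\|\le1$, $\|\theta\|\le3\rho$. By duality in $\ell^2$, the $L^2$ norm of an increment equals the supremum of the same increment of $\sum_jc_jw_j$ over $\sum_j|c_j|^2\le1$. By (S3) and Cauchy's estimate, this is at most $L\|u-u'\|+L\|\theta-\theta'\|/\rho$. In the same way, the standard deviation is at most $L$. The same bounds hold for $\Gamma^g$. Applying the quoted inequality to real and imaginary parts, we obtain, uniformly in $N$,
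$$(\mathbb E\|\Gamma\|^{2M})^{1/(2M)}\le C_1(d+M)^{1/2}. \tag{S7}$$

*The growth of $Df$.* By Lemma S1 and Cauchy's estimate, $\|Df(\bar w+h)\|\le C$ for $\|h\|\le\delta/2$. A polynomial of degree at most $M$ that is bounded by one on the unit disc is bounded by $|\zeta|^M$ at any $|\zeta|\ge1$, by the maximum principle. Applying this along complex lines gives, for all $h\in\mathcal B$,
$$\|Df(\bar w+h)\|\le C\max(1,2\|h\|/\delta)^M .$$

Now take $\sigma=\delta/\{2C_1(d+M)^{1/2}\}$. By (S7), the right-hand side of (S6) is at most
$$C\{1+\mathbb E(2\sigma\|\Gamma\|/\delta)^{2M}\}\le2C.$$
Letting $N\to\infty$ gives $r!\,v_r\le2C\sigma^{2-2r}$, which proves the lemma. $\square$

We now complete the proof of Theorem 4, with $\eta_0=\delta/2$. Let $h_k$ be the mean of $W_i-\bar w$ over block $k$. By multilinearity,
$$|I|^Mf(\mathbb P_IW)=\sum_{r=0}^M\ \sum_{(k_1,\dots,k_M)\in I^M}T_r(h_{k_1},\dots,h_{k_r}).$$
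By inclusion and exclusion, a tuple survives the alternating sum (4) only if it contains every block, that is, only if it is a permutation. Hence
$$\hat\psi=f(\bar w)+\sum_{r=1}^M\binom Mr^{-1}\sum_{k_1<\dots<k_r}T_r(h_{k_1},\dots,h_{k_r}). \tag{S8}$$
The $h_k$ are independent and centered. The summands in (S8) are therefore centered and mutually uncorrelated, and those of order $r$ have second moment $v_r/m^r$. In particular, $\mathbb E\hat\psi=f(\bar w)$, and Lemma S1 gives the bias bound.

Since $1\le d\le cn$ and $M\le1+\log n/\log R$, the ratio $(d+M)/n$ is as small as we wish when $c$ is small. In particular, $Mm\ge n/2$. We also have $\binom Mr\ge(M/r)^r\ge M^r/(e^rr!)$. By Lemma S2, the terms of order $r\ge2$ have total variance
$$\sum_{r=2}^M\binom Mr^{-1}\frac{v_r}{m^r}\le\sum_{r=2}^M\Big(\frac{2e}n\Big)^rr!\,v_r\le\sum_{r\ge2}\frac{(2eC)^r(d+M)^{r-1}}{n^r}\le\frac{C'(d+M)}{n^2}.$$

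The term of order one is the average of $Df(\bar w)[W_i-\bar w]$ over the first $Mm$ units. By Lemma S1, replacing these summands by $\varphi^*(O_i)$ costs at most $C/n^2$ in mean square. By (S4), $\mathbb E\varphi^{*2}\le C$. Replacing the average over $Mm$ units by the average over all $n$ units therefore costs
$$\mathbb E\varphi^{*2}\,\{(Mm)^{-1}-n^{-1}\}\le CM/n^2 .$$
Combining these bounds with the bias bound gives the remainder bound. The bound on the mean squared error follows. $\square$

## S3 Proofs of Theorems 1 and 3

We verify Assumption 4 for the functions in (1), with $\rho$ as in Section S1. Part (i) is clear. For complex $\theta$, we have $|\exp(\theta^{\mathrm T}S_a)|=\exp\{(\operatorname{Re}\theta)^{\mathrm T}S_a\}$. Part (ii) then follows from (S1), the bound on $\mathbb E\{Y(a)^4\}$, and the Cauchy–Schwarz inequality. Part (iii) follows from Lemma 1 and (S2). All constants depend only on $\kappa$.

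By Lemma 1, $\psi^*=\psi_a$. Moreover,
$$D\bar U(\theta_a^*)=\mathbb E(B_aw_aS_aS_a^{\mathrm T}),\qquad D\bar g(\theta_a^*)=\mathbb E(B_aw_aYS_a^{\mathrm T}),$$
so $\varphi^*=\varphi_a$. Applying Theorem 4 for $a=0,1$ and taking the difference proves Theorem 1.

For Theorem 3, note that $\|b_a\|\le C$, so $\mathbb E|\varphi|^3\le C$ by Hölder's inequality and (S1). The remainder in Theorem 1 is $o_P(n^{-1/2})$. Lyapunov's theorem then gives $(n/V)^{1/2}(\hat\tau-\tau)\to\mathcal N(0,1)$.

Next, $Q\to\infty$ and $(d+\log n)/n_Q\to0$. Let $\hat\tau_q$ be the estimate from group $q$, and let $\xi_q$ be $n_Q^{-1/2}$ times the sum of $\varphi(O_i)$ over that group. By Theorem 1,
$$\mathbb E\{n_Q^{1/2}(\hat\tau_q-\tau)-\xi_q\}^2\to0.$$
By the triangle inequality, $\hat V^{1/2}$ differs from the sample standard deviation of the $\xi_q$ by $o_P(1)$. The $\xi_q$ are independent and identically distributed, with mean zero and variance $V$. Their third absolute moments are bounded, by Rosenthal's inequality. The weak law for triangular arrays gives $\hat V-V=o_P(1)$, and Slutsky's theorem completes the proof. $\square$

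## S4 Proof of Theorem 2

Let $k=d-1$, $\omega^2=\min(1,k^{1/2}/n)/4$, and $v\in\{-k^{-1/2},k^{-1/2}\}^k$. Under $P_v$, let $\mathbb P(A=1)=1/2$ and
$$X\mid A\sim\mathcal N(A\omega v,I_k),\qquad Y(0)=0,\qquad Y(1)=\omega(v^{\mathrm T}X-\omega)+(1-\omega^2)^{1/2}\epsilon,$$
where $\epsilon$ is standard normal and independent of $(X,A)$. Let $P_0$ be the same law with $\omega=0$.

Under $P_v$, $\operatorname{logit}e(X)=\omega v^{\mathrm T}X-\omega^2/2$, so all the models are correct. Assumptions 1–3 hold with an absolute constant, because $X$ is a standard normal vector plus an independent shift of norm at most $1/2$. The ATE is $-\omega^2/2$ under $P_v$ and zero under $P_0$.

The likelihood ratio of $P_v$ to $P_0$ is $\ell_v=1-A+A\,\ell(v^{\mathrm T}X,Y)$. Here $\ell$ is the density, relative to the standard bivariate normal law, of the normal law with mean $(\omega,0)$, unit variances and correlation $\omega$. A Gaussian integral gives, under the standard law,
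$$\mathbb E\ell^2=(1-\omega^2)^{-1}\exp\{\omega^2/(1-\omega^2)\}\le1+4\omega^2 .$$

Expand $\ell(x,y)=\sum_{j\ge0}c_j(y)H_j(x)$ in orthonormal Hermite polynomials. We have $c_0=1$, because the second marginal is standard normal under both laws. Therefore
$$\mathbb E_0(\ell_v\ell_{v'})=1+\frac12\sum_{j\ge1}\mathbb E(c_j^2)\,(v^{\mathrm T}v')^j\le\exp(2\omega^2|v^{\mathrm T}v'|).$$

Let $\bar P$ be the mixture of $P_v^n$ over uniform $v$. For independent uniform $v$ and $v'$, Hoeffding's lemma gives
$$\mathbb E_0(d\bar P/dP_0^n)^2\le\mathbb E\exp(2n\omega^2|v^{\mathrm T}v'|)\le2\exp(2n^2\omega^4/k)\le2e^{1/8}<3 .$$

Suppose that $\tilde\tau$ has root mean squared error at most $r$ under $P_0$ and under every $P_v$. By the Cauchy–Schwarz inequality,
$$\omega^2/2\le\big|\bar{\mathbb E}\,\tilde\tau\big|+\big|\bar{\mathbb E}(\tilde\tau+\omega^2/2)\big|\le(\sqrt3+1)\,r .$$
Hence $r\ge\omega^2/6$, which is the stated bound. $\square$
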